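\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}
\title{Log canonical closures of holomorphic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a projective variety or a germ of a complex space, and $U^0\subset U$ a Zariski open set. Let $(X^0,\Delta^0)$ be a klt pair with a projective holomorphic map to $U^0$, over which $K_{X^0}+\Delta^0$ is pseudo-effective. We show that if the pair has a simultaneous log resolution away from a proper analytic subset of $U$, then it has a good minimal model which extends to a projective good minimal model over $U$. No extension of $X^0$ over $U$ is assumed. We also treat log canonical pairs whose non-klt centers do not dominate the canonical model, and we prove finite generation of the log canonical algebra for every proper log canonical closure of such a pair, K\"ahler or not.
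\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We work with complex analytic spaces and $\Q$-divisors. The letter $U$ denotes a normal projective variety or a germ of a normal complex space, and $U^0\subset U$ is the complement of a proper analytic subset.

Hacon and Xu proved that a dlt pair $(X,\Delta)$, projective over a variety $U$, has a good minimal model over $U$ if it has one over $U^0$ and the images of its non-klt centers meet $U^0$ (\cite[1.1]{HX13}; see also \cite{Birkar12}). By the recent proof of log abundance \cite{OpenAI26, HJL26}, pseudo-effectivity of $K_X+\Delta$ is now enough. These results and their analytic versions \cite{Fujino22, EH25, HW26} start from a space $X$ which is projective or K\"ahler over all of $U$.

For an algebraic family over $U^0$ such a space always exists. A holomorphic family can have an essential singularity along $U\setminus U^0$, even when it is smooth: blow up a transcendental section of a constant family. Our main result is that the good minimal model extends nevertheless.

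\begin{theorem}\label{t-main}
Let $f^0:X^0\to U^0$ be a projective surjective holomorphic map with connected fibers, and $(X^0,\Delta^0)$ a log canonical pair. Assume that
\begin{enumerate}
\item[(a)] some log resolution of $(X^0,\Delta^0)$ is log smooth over the complement of a proper analytic subset of $U$, and
\item[(b)] the very general fiber has a good minimal model, none of whose non-klt centers dominates its canonical model.
\end{enumerate}
Then there are a log canonical pair $(X',\Delta')$, projective over $U$, and a bimeromorphic map $\phi:X^0\dashrightarrow X'\times_UU^0$ over $U^0$, such that $K_{X'}+\Delta'$ is semi-ample over $U$ and $\phi$ identifies the log canonical algebras over $U^0$.

If $(X^0,\Delta^0)$ is klt, then we can take $(X',\Delta')$ klt and $\phi$ a good minimal model of $(X^0,\Delta^0)$ over $U^0$.
\end{theorem}

For klt pairs, (b) just says that $K_{X^0}+\Delta^0$ is pseudo-effective over $U^0$. It also holds whenever the general fiber is log canonical of log general type. Condition (a) holds if $(X^0,\Delta^0)$ extends to a pair which is proper over $U$. Such a closure need not have a minimal model in its own bimeromorphic class, cf.\ \eqref{e-hopf}, but it does have a canonical model.

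\begin{theorem}\label{t-fg}
Let $\bar f:\bar X\to U$ be a proper surjective holomorphic map with connected fibers, and $(\bar X,\bar\Delta)$ a log canonical pair. Assume that $\bar f$ is projective over $U^0$ and that {\rm (b)} holds. Then
$$\bigoplus_{m\ge0}\bar f_*\OO_{\bar X}(\lfloor m(K_{\bar X}+\bar\Delta)\rfloor)$$
is a locally finitely generated $\OO_U$-algebra.
\end{theorem}

Here the fibers over $U\setminus U^0$ are arbitrary compact complex spaces, and they may contain non-klt centers.

Taking $U$ projective in \eqref{t-main} gives an algebraicity theorem.

\begin{corollary}[Algebraicity of minimal models]\label{c-alg}
Let $X^0\to U^0$ be a smooth projective holomorphic family of connected non-uniruled manifolds over a smooth quasi-projective variety. Then $X^0$ has a good minimal model over $U^0$ which is an algebraic family.
\end{corollary}

Taking $U$ to be a disc gives an analytic form of the valuative criterion \cite[1.5]{HX13}.

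\begin{corollary}[Stable limits]\label{c-stable}
Let $(X^0,\Delta^0)$ be a log canonical pair which is projective and log smooth over a punctured disc, with connected fibers of log general type. After shrinking the disc and a base change $t\mapsto t^n$, its relative log canonical model extends to a pair $(X,\Delta)$, projective over the disc, such that $K_X+\Delta$ is relatively ample and $(X,\Delta+X_0)$ is log canonical.
\end{corollary}

\begin{rmk}
The closest earlier result which assumes no closure is the big Picard theorem of Deng, Lu, Sun and Zuo \cite{DLSZ24}. It extends holomorphic maps from a punctured disc to the base of an algebraic family of polarized manifolds with semi-ample canonical bundle and quasi-finite moduli map. In \eqref{t-main} there is a boundary, the fibers need not be minimal, and their minimal models may be singular.

In Section \ref{s-rem} we show that (a) cannot be dropped, and that the last assertion of \eqref{t-main} fails for log canonical pairs. We do not treat the case where a non-klt center dominates the canonical model. When a projective closure is given, that case is covered by \eqref{t-gmm} below.
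\end{rmk}

The proof of \eqref{t-main} has three steps. In Section \ref{s-pic} we show that a relative pluricanonical form of moderate growth on a log smooth family over a punctured disc vanishes on only finitely many fibers near the puncture. The argument uses the cyclic covers and iterated Kodaira--Spencer maps of Viehweg and Zuo \cite{VZ03}. Their norms are combined in the spirit of \cite{Schumacher12, TY15} and estimated by Nevanlinna theory, as in \cite{DLSZ24}. No algebraic parameter space is needed for this.

In Section \ref{s-can} we use these forms to extend the base of the Iitaka fibration over $U$. In Section \ref{s-fib} we extend the fibration itself. Ambro's theorem on the moduli part \cite{Ambro05} lets us write the moduli of its fibers as ratios of forms of moderate growth, and the same forms control the remaining finite twist. Section \ref{s-proof} contains the proofs of the results stated above.

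\section{Preliminaries}
We use the terminology of \cite{KM98}, and \cite{Fujino22} for complex spaces. We write $a(E;X,\Delta)$ for the log discrepancy. A proper map is \emph{projective} if it has a relatively ample line bundle. Resolutions and flattenings are locally projective. A germ is represented by a small Stein space, which we shrink when needed. The field of meromorphic functions on $Y$ is $\mathcal M(Y)$. A superscript $0$ denotes restriction to $U^0$.

Let $Y$ be proper over $U$. An analytic subset of a dense Zariski open subset of $Y$ is \emph{tame} if its closure in $Y$ is analytic. A divisor is tame if its support is. This holds as soon as the support lies in a proper analytic subset of $Y$, and the divisor then has finitely many components.

We use three classical extension theorems, for a normal space $Y$ and a dense Zariski open subset $Y'$.
\begin{enumerate}
\item[(E1)] A meromorphic function on $\D^{e-1}\times\D^*$ extends to $\D^e$ if it extends meromorphically to $\{z\}\times\D$ for almost every $z$ (E.~E.~Levi, cf.\ \cite[Chapter 1]{Siu74}). Meromorphic functions also extend across subsets of $Y$ of codimension at least two.
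\item[(E2)] An element of $\mathcal M(Y')$ which is algebraic over $\mathcal M(Y)$ lies in $\mathcal M(Y)$.
\item[(E3)] A finite \'etale cover of $Y'$ extends uniquely to a finite normal cover of $Y$ (Grauert--Remmert).
\end{enumerate}

\subsection{Minimal models}
A \emph{good minimal model} of $(X,\Delta)$ is a bimeromorphic map to a pair $(X^m,\Delta^m)$ over the same base which extracts no divisor, takes $\Delta$ to $\Delta^m$, and strictly increases the log discrepancy of each contracted divisor, and for which $K_{X^m}+\Delta^m$ is relatively semi-ample. We do not ask for $\Q$-factoriality. Two such models are crepant and isomorphic in codimension one.

\begin{theorem}\label{t-gmm}
Let $(W,\Delta)$ be a log smooth pair with coefficients in $[0,1]$, projective over $U$. If $K_W+\Delta$ is pseudo-effective over $U$, then $(W,\Delta)$ has a good minimal model which is projective over $U$.
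\end{theorem}

For varieties this is \cite[11.1]{OpenAI26}; see also \cite[1.1]{HJL26}. The case of a germ follows, because existence of minimal models and abundance pass from projective varieties to projective maps of complex spaces \cite{EH25, Fujino25}.

\begin{lemma}\label{l-rigid}
Let $W$ be a manifold, projective over $U$. Let $E\subset W^0$ be a divisor whose components dominate $U^0$. If $E_u$ is exceptional for a birational contraction of $W_u$ for very general $u$, then $E$ is tame.
\end{lemma}
\begin{proof}
There are finitely many components, so we may assume that $E$ is prime. Each component of $E_u$ is the only effective divisor in its numerical class, so it is an isolated point of the Chow space of $W_u$. The relative Chow space of $W/U$ has countably many components, each proper over $U$. By Baire's theorem, one of them contains such a point for a non-meagre set of $u$. It is generically finite over $U$, and its cycles sweep out a divisor of $W$ which contains $E$.
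\end{proof}

\subsection{Fiber integrals}\label{ss-int}
Let $g:X\to Y$ be a proper surjective map of manifolds. For a meromorphic section $x$ of $kK_{X/Y}$ put
$$\|x\|(y)=\Big(\int_{X_y}|x|^{2/k}\Big)^{k/2}.$$
Assume that this is finite and nonzero for general $y$. For a prime divisor $P\subset Y$ put
$$w_P(x)=\min_E\frac{1+\ord_E(x)/k}{\ord_E(g^*P)}.$$
Here $E$ runs over the prime divisors dominating $P$ on smooth modifications $\hat X$ of $X$, and $x$ is regarded as a section of $kK_{\hat X/Y}$. The minimum is attained on a log resolution. Integrating monomials on that resolution shows that, near a general point of $P=\{t=0\}$,
$$\|x\|^{2/k}\asymp|t|^{2w_P(x)-2}\,\big|\log|t|\big|^{b}$$
for some $b\ge0$. This computation needs no K\"ahler hypothesis. In particular $w_P(x)\ge1$ if $\|x\|$ has at most logarithmic growth.

\subsection{Families of Calabi--Yau pairs}
A \emph{Calabi--Yau pair} is a projective klt pair $(V,\Gamma)$ with $K_V+\Gamma\sim_\Q0$. Fix $m$ and $n'$, and write $\PGL$ for $\PGL_{n'+1}$. Consider Calabi--Yau pairs with $m(K_V+\Gamma)\sim0$ which are embedded in $\PP^{n'}$ by a complete linear system. The pairs of cycles $(V,m\Gamma)$ of given degrees form a constructible subset of a product of two Chow varieties.

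\begin{proposition}\label{p-slice}
Let $\mathcal H$ be an irreducible, locally closed, $\PGL$-stable set of such pairs. After shrinking $\mathcal H$, there is a smooth subvariety $S\subset\mathcal H$ with the following properties.
\begin{enumerate}
\item The map $\PGL\times S\to\mathcal H$ is finite and \'etale, and the universal family $(\mathcal V,\Gamma)\to S$ has a simultaneous log resolution.
\item On a smooth projective compactification $\bar S$ there is a big $\Q$-line bundle $M$ such that, over $S$ and for divisible $k$, the sections of $kM$ are the sections of $k(K_{\mathcal V/S}+\Gamma)$. For a local generator $x$ of $kM$, both $\|x\|$ and $\|x\|^{-1}$ have at most logarithmic growth along $\bar S\setminus S$.
\item $M$ is semi-ample.
\end{enumerate}
\end{proposition}
\begin{proof}
For a Calabi--Yau pair, $\operatorname{Aut}^0(V,\Gamma)$ is an abelian variety of dimension $h^1(\OO_V)$ \cite{Ambro05, Xu20}. So the stabilizers in $\PGL$ are finite. It follows that $\operatorname{Aut}^0(V,\Gamma)$ acts transitively on the line bundles algebraically equivalent to a given ample one. Hence each isomorphism class of pairs meets only countably many orbits in $\mathcal H$.

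Choose $S$ dominant and generically finite over a rational quotient of $\mathcal H$. The map $\PGL\times S\to\mathcal H$ is then equivariant, dominant and generically finite, and (1) holds after shrinking.

Let $M$ be the moduli part of the family, on a model to which it descends. It is the canonical extension of a Hodge line bundle \cite{Ambro05, Kollar07}, which gives the growth estimate \cite{CKS86}. By \cite[3.3]{Ambro05}, after a generically finite base change, the family and its moduli part are generically pulled back from a family with big moduli part. Each isomorphism class occurs only countably often in $S$, so the base of that family has the same dimension as $S$. Thus $M$ is big.

Finally, (3) holds on a suitable model by the b-semi-ampleness theorem of \cite{BFMT25}. It is needed only for \eqref{t-fg}.
\end{proof}

\section{Pluricanonical forms of moderate growth}\label{s-pic}

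\subsection{Families over a punctured disc}

\begin{proposition}\label{p-zeros}
Let $(X,\Delta)$ be a klt pair which is proper, locally projective and log smooth over $\D^*$. Let $s\ne0$ be a section of $m(K_{X/\D^*}+\Delta)$ such that
$$\int_{\D^*}\|s\|^{\epsilon}\,|t|^N\,|dt|^2<\infty$$
for some $\epsilon,N>0$. Then $s$ vanishes identically on only finitely many fibers $X_t$ with $|t|<1/2$.
\end{proposition}
\begin{proof}
Let $d$ be the relative dimension. Let $\pi:\hat X\to X$ be a resolution of the cover obtained by taking an $m$-th root $\alpha$ of $s$. Outside a discrete set $T\subset\D^*$, the pair $(\hat X,\pi^{-1}\Delta)$ is log smooth over $\D^*$.

Locally $\alpha=\chi\,\pi^*\eta$, where $\eta$ generates $\Omega^d_{X/\D^*}(\log\Delta)$. The coefficients of $\Delta$ are less than one, so $\chi$ is holomorphic and vanishes on $\pi^{-1}\Delta$. Therefore, for $t\notin T$, contraction with $\alpha$ defines maps
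\begin{equation}\label{eq-contr}
\pi^*\textstyle\bigwedge^jT_{X_t}(-\log\Delta)\longrightarrow\Omega^{d-j}_{\hat X_t}\qquad(j\ge0).\tag{$*$}
\end{equation}
In particular $\alpha$ is holomorphic on $\hat X_t$.

Let $\theta$ be the Higgs field of $H^d(\hat X_t)$ in the direction $\partial_t$, and put
$$v_j=\theta^j\alpha\in H^{d-j,j}(\hat X_t).$$
Cup product with the class of a K\"ahler form defined near $\hat X_t$ kills $\alpha$ and commutes with $\theta$. So $v_j$ is primitive for every such form, and its squared Hodge norm $u_j=|\int v_j\cup\bar v_j|$ does not depend on the form. Up to a constant, $u_0=\|s\|^{2/m}$.

\medskip\noindent\textbf{Step 1.} \emph{Near each point $t_0\in\D^*$, including the points of $T$, we have $u_j\le Cu_0$.}

Choose a K\"ahler form $\omega$ near $X_{t_0}$, and a smooth lift of $\partial_t$ which is logarithmic along $\Delta$. Its $\bar\partial$ along the fibers is a smooth $(0,1)$-form $\kappa$ with values in $T_{X_t}(-\log\Delta)$, representing the Kodaira--Spencer class. By \eqref{eq-contr}, $\beta=\pi^*\kappa^j\lrcorner\,\alpha$ is a smooth $\bar\partial$-closed form on $\hat X_t$. The differential of $\pi$ sends the Kodaira--Spencer class of $(\hat X_t,\pi^{-1}\Delta)$ to $\pi^*[\kappa]$. Hence $\beta$ represents $\pm v_j$.

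Let $\omega'$ be a K\"ahler form near $\hat X_t$, and put $\omega_\delta=\pi^*\omega+\delta\omega'$ for $0<\delta\le1$. The harmonic representative of $v_j$ is primitive and has minimal norm. So, with a constant depending only on $d$,
$$u_j\le C\int_{\hat X_t}|\pi^*\kappa^j|^2_{\omega_\delta}\,|\alpha|^2 .$$
We let $\delta\to0$. Locally $\kappa^j$ is a combination, with bounded coefficients, of terms $d\bar z_J\otimes\partial_I$, where $\partial_I$ is a holomorphic logarithmic polyvector field. Since $\omega_\delta\ge\pi^*\omega$, the norms $|\pi^*d\bar z_J|_{\omega_\delta}$ are bounded. Moreover
$$|\partial_I|^2_{\omega_\delta}|\alpha|^2\le|\partial_I|^2_{\omega_1}|\alpha|^2=C\,|\partial_I\lrcorner\,\alpha|^2_{\omega_1}\,\omega_1^d,$$
which is integrable by \eqref{eq-contr}. Dominated convergence now gives
$$u_j\le C\int_{X_t}|\kappa^j|^2_\omega\,|s|^{2/m}.$$
As $|\kappa|_\omega$ is bounded near $X_{t_0}$, Step 1 follows.

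\medskip\noindent\textbf{Step 2.} Let $k$ be the largest index with $v_k\not\equiv0$. Put $a_j=u_j/u_{j-1}$ for $1\le j\le k$, and $a_0=a_{k+1}=0$. Griffiths' formula for the curvature of Hodge bundles \cite{Griffiths70} gives, away from $T$ and the zeros of the $u_j$,
$$\partial_t\partial_{\bar t}\log u_j\ge\frac{|\theta^*v_j|^2-|\theta v_j|^2}{u_j}\ge a_j-a_{j+1}.$$
For $j\ge1$ the second inequality holds because $u_j=\langle v_{j-1},\theta^*v_j\rangle$. Set
$$w=\sum_{j=0}^k(j+1)\log u_j=c\log u_0+\sum_{j=1}^kb_j\log a_j,$$
where $c$ and the $b_j$ are positive integers. Put $b=\sum b_j$. Then $\partial_t\partial_{\bar t}w\ge\sum_ja_j\ge0$, and if $k\ge1$ this gives
$$\partial_t\partial_{\bar t}w\ge\exp\big((w-c\log u_0)/b\big).$$
By Step 1, $w$ is locally bounded above, so it is subharmonic on all of $\D^*$. If $s$ vanishes on $X_{t_0}$, then Step 1 also gives $w\le\frac2m\log|t-t_0|+C$ near $t_0$. So it suffices to show that the Riesz measure of $w$ has finite mass near the puncture.

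\medskip\noindent\textbf{Step 3.} Let $\Phi(x)$ and $\ell(x)$ be the means of $w$ and $\log u_0$ on the circle $|t|=e^{-x}$. The function $\Phi$ is convex, and we must show that $\Phi'$ is bounded above. Suppose not. Then $\Phi(x)/x\to\infty$.

The growth hypothesis and Jensen's inequality give $\ell(x)\le Cx$ outside a set of finite measure. If $k=0$, then $\Phi=\ell$, which is a contradiction. If $k\ge1$, Step 2 and Jensen's inequality give
$$\Phi''\ge e^{-2x}\exp\big((\Phi-c\ell)/b\big)\ge e^{\Phi/(2b)}$$
for large $x$ outside a set of finite measure. On the other hand, $\Phi'/\Phi^2$ and $\Phi''/(\Phi')^2$ are integrable at infinity. So $\Phi''\le\Phi^4$ outside a set of finite measure, and we again have a contradiction.
\end{proof}

\subsection{Families over $U^0$}\label{ss-setup}
Until the end of Section \ref{s-fib} we fix the following data.
\begin{itemize}
\item $X\to X^0$ is a resolution, and $L$ is the pull back of an $f^0$-ample line bundle.
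\item $(X,\Delta)$ is a log smooth klt pair, and $K_X+\Delta$ is pseudo-effective over $U^0$.
\item $U^1\subset U^0$ is a dense Zariski open subset of $U$ over which $X$, together with $\Delta$ and the exceptional divisor, is log smooth. A superscript $1$ denotes restriction to $U^1$.
\end{itemize}
We shrink $U^1$ so that it is a Stein manifold whose canonical bundle is generated by a form $du$, meromorphic on $U$. We also choose $z_i\in\mathcal M(U)$ which embed $U^1$ as a closed submanifold of an affine space, or of the product of a ball and an affine space. Put $\tau=1+\sum|z_i|^2$. The measure $\tau^{-N}|du|^2$ is finite for $N\gg0$.

\begin{defn}
A section $s$ of $m(K_{X^1/U^1}+\Delta)$ is \emph{moderate} if $\int_{U^1}\|s\|^\epsilon\,\tau^{-N}|du|^2<\infty$ for some $\epsilon,N>0$.
\end{defn}

By H\"older's inequality, the moderate sections form a graded ring.

\begin{corollary}\label{c-coeff}
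Let $s,s_1,\dots,s_r$ be moderate sections of the same degree, with $s_1,\dots,s_r$ independent on the general fiber. If $s=\sum\varphi_is_i$ with $\varphi_i\in\mathcal M(U^1)$, then $\varphi_i\in\mathcal M(U)$. The same holds locally on $U$.
\end{corollary}
\begin{proof}
The $r$-fold fiber product of $(X^1,\Delta)$ is klt and log smooth over $U^1$. On it, $\sigma=\det(\mathrm{pr}_j^*s_i)$ is a nonzero moderate section. Replacing $s_i$ by $s$ shows that $\varphi_i\sigma$ is moderate too.

Take coordinates $\D^{e-1}\times\D^*$ at a general point of a divisorial component of $U\setminus U^1$. By Fubini's theorem, both sections satisfy the growth hypothesis of \eqref{p-zeros} on almost every disc $\{z\}\times\D^*$. Apply \eqref{p-zeros} to $\sigma$, and to $(\varphi_i-c)\sigma$ for $c\in\C$. On such a disc, $\varphi_i$ is constant, or it takes each value of $\PP^1$ only finitely often near the puncture. By Picard's theorem it is meromorphic there. We conclude by (E1).
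\end{proof}

Near a point of $U^0$, holomorphic log pluricanonical forms of $(X,\Delta)$ have finite volume, so they are moderate there. Thus \eqref{c-coeff} shows that \emph{moderate sections extend meromorphically over $U^0$}.

We now construct moderate sections. We allow a twist by a $\Q$-line bundle with a singular metric $h$. The norm is then $\|s\|=(\int|s|^{2/m}h)^{m/2}$, and moderate sections are defined as before.

\begin{lemma}\label{l-exist}
Let $Z$ be a resolution of a space which is projective over $U^1$ with connected fibers. Let $\Lambda$ be a $\Q$-line bundle on $Z$ with a semipositive singular metric $h$, and let $m\ge2$ be such that $m\Lambda$ is a line bundle. Assume that for almost every $u$ the space $H^0(Z_u,m(K_{Z_u}+\Lambda))$ is nonzero and consists of sections of finite norm. Then there is a Hilbert space $\mathbb H_m$ of moderate sections of $m(K_{Z/U^1}+\Lambda)$ which maps onto this space for almost every $u$.

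If $Z=X^1$ and $(\Lambda,h)$ is given by $\Delta$, then for every $u\in U^1$ the image of $\mathbb H_m$ contains the restrictions of all sections defined near $X_u$.
\end{lemma}
\begin{proof}
On a general fiber put $e^\beta=\sup_{\|s\|=1}|s|^{2/m}$. By \cite{BP08, PT18}, $\beta$ extends to a plurisubharmonic weight on $K_{Z/U^1}+\Lambda$. Let $\mathbb H_m$ be the space of sections with
$$\int_Z|s|^2e^{-(m-1)\beta}\,h\,\tau^{-N}|du|^2<\infty,$$
for a fixed large $N$. A section $s$ of norm one on a general fiber satisfies $\int_{Z_u}|s|^2e^{-(m-1)\beta}h\le1$. So it extends to an element of $\mathbb H_m$ by the Ohsawa--Takegoshi theorem \cite{Demailly16}. To apply that theorem, first remove a hypersurface of $Z$, not containing $Z_u$, with Stein complement; the extension is $L^2$, so it extends across this hypersurface.

In the log smooth case, the norm of a local section $s$ is continuous in $u$. Since $\beta$ is upper semicontinuous, $|s|^{2/m}\le\|s\|^{2/m}e^\beta$ holds on every fiber. So the same argument applies to every $u$.

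It remains to check that $\mathbb H_m$ consists of moderate sections. On a general fiber, choose a basis $e_1,\dots,e_r$ of vectors of norm one whose determinant has maximal absolute value. Every vector of norm one has coordinates of absolute value at most one. Hence $e^\beta\le\sum|e_i|^{2/m}$, and $\int_{Z_u}e^\beta h\le r$. H\"older's inequality gives
$$\|s\|^2\le r^{m-1}\int_{Z_u}|s|^2e^{-(m-1)\beta}h ,$$
as required.
\end{proof}

\section{Closure of the canonical model}\label{s-can}
Choose a divisible $m\ge2$ such that, for very general $u$, the ring $\bigoplus_jH^0(X_u,jm(K_{X_u}+\Delta_u))$ is generated in degree one. By \eqref{l-exist} there are moderate sections $s_0,\dots,s_n$ of degree $m$ which form a basis on the general fiber. They define a meromorphic map $X\dashrightarrow U^0\times\PP^n$.

\begin{proposition}\label{p-base}
The image of this map has analytic closure in $U\times\PP^n$. Let $Y$ be the normalization of the closure. Then $Y_u$ is the canonical model of $(X_u,\Delta_u)$ for very general $u$, and $s/s_0^j\in\mathcal M(Y)$ for every moderate section $s$ of degree $jm$.
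\end{proposition}
\begin{proof}
In each degree $j$, choose monomials in the $s_i$ which form a basis on the very general fiber. By \eqref{c-coeff}, every moderate section of degree $jm$ is a combination of these with coefficients in $\mathcal M(U)$. In particular this holds for the other monomials. So the equations of the very general fiber of the image are defined over $\mathcal M(U)$. The closure is the dominant component of the analytic set which they define. The last assertion follows as well.
\end{proof}

\begin{lemma}\label{l-div}
There is a proper analytic subset $\Sigma\subset Y$ with the following property. Every prime divisor $P\subset Y^1$ not contained in $\Sigma$ is dominated by a prime divisor $E\subset X^1$ along which $s_0$ does not vanish, as a section of $m(K_X+\Delta)$. If $P$ does not dominate $U^1$, then $P=Y_Q$ and $E=X_Q$ are the preimages of a prime divisor $Q\subset U^1$.
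\end{lemma}
\begin{proof}
We include in $\Sigma$ the hyperplane section corresponding to $s_0$. We also include the preimage of a proper analytic subset of $U$, outside which $Y\to U$ is flat with integral fibers embedded in $\PP^n$.

Suppose that $P$ dominates $U^1$, and let $u$ be very general. A component of $P_u$ is dominated by a divisor on a good minimal model of $(X_u,\Delta_u)$. This is a divisor on $X_u$ which is not in the base locus of the $s_i$. It lies on a component $E$ of the preimage of $P$, and $E$ has the required property.

Otherwise $P=Y_Q$. We have to show that $X_Q$ dominates $Y_Q$ for all $Q$ outside a tame set.

We first claim that if moderate sections $t_1,\dots,t_r$ of degree $jm$ form a basis on the general fiber, then the prime divisors $Q$ over which they are dependent form a tame set. There are countably many such $Q$. By \eqref{l-exist} and Baire's theorem, there are $t_1',\dots,t_r'\in\mathbb H_{jm}$ which are independent over a general point of each of them. Express the $t_i$ in terms of the $t_i'$. By \eqref{c-coeff} the determinant is a nonzero element of $\mathcal M(U)$. It vanishes along each $Q$, which proves the claim.

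Next, by semicontinuity there is an integer $c$ such that $cL-m(K_X+\Delta)$ has a nonzero section on every fiber $X_q$ over $U^1$. Put $\delta=(cL)^d\cdot X_q$, where $d=\dim X_q$. Let $I$ be the image of $X_q$ under the $s_i$, and $H$ the moving part of this linear system on a resolution. Since $L$ is nef and big on $X_q$,
$$\deg I\le H^{\dim I}\cdot(cL)^{d-\dim I}\le\delta .$$
So $I$ is cut out set-theoretically by forms of degree $\delta$. Choose monomials of degree $\delta$ which form a basis of the degree $\delta$ part of the coordinate ring of $Y_q$, for all $q$ outside a tame set. By the claim, they are independent on $X_q$ for general $q\in Q$, provided that $Q$ lies outside a tame set. Then every form of degree $\delta$ vanishing on $I$ vanishes on $Y_q$, and so $I=Y_q$.
\end{proof}

\section{Closure of the Iitaka fibration}\label{s-fib}

\begin{proposition}\label{p-closure}
There are a manifold $W$, projective over $U$, and a bimeromorphic map $X\dashrightarrow W^0$ over $U^0$ such that
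\begin{enumerate}
\item the divisors of the meromorphic pluricanonical forms $s_i\,du^m$ on $W^0$ are tame, and
\item for all prime divisors $Q\subset U^1$ outside a tame set, $W_Q$ is prime and is the birational transform of $X_Q$.
\end{enumerate}
\end{proposition}

The proof takes up this section. By flattening and resolution, choose smooth modifications $Z\to Y^0$ and $\hat X\to X$ such that $g:\hat X\to Z$ is holomorphic, and every divisor whose image in $Z$ has codimension at least two is exceptional over $X$. Let $\hat\Delta$ be the positive part of the crepant pull back of $\Delta$. We may assume that $(\hat X,\hat\Delta)$ is log smooth, so it is klt.

\subsection{The classifying map}
On a very general fiber $F$ of $g$, the divisor $K_F+\hat\Delta_F$ has Kodaira dimension zero. Let $N$ be the part of the zero divisor of $s_0$, as a section of $m(K_{\hat X}+\hat\Delta)$, which dominates $Z$. A good minimal model of $(F,\hat\Delta_F)$ contracts exactly the components of $N_F$, and it is a Calabi--Yau pair. The transform of $L$ is big on it, so it has an ample model $(V,\Gamma)$ by \cite{BCHM10}. This is again a Calabi--Yau pair, and the form induced by $s_0$ on $V$ has divisor $-m\Gamma$. For suitable integers $a$ and $b$, the system $|(aL+bN)|_F|$ embeds $V$ by a complete linear system. By Baire's theorem we can fix $a$ and $b$ which work for a non-meagre set of fibers.

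A projective frame of $g_*\OO(aL+bN)$ at a general point of $Z$ determines a pair of cycles $(V,m\Gamma)$ in some $\PP^{n'}$. This defines an equivariant map from the frame bundle to a product of Chow varieties. It is meromorphic on the natural compactification of the frame bundle over $Z$. By constructibility, the Zariski closure of its image has a dense invariant open subset $\mathcal H$ to which \eqref{p-slice} applies. Let $S\subset\mathcal H$ be the resulting slice.

Consider the frames which take $(V,\Gamma)$ to a member of $S$, and take a component of their closure which dominates $Z$. It is proper and generically finite over $Y^0$. Its normalized Stein factorization is a finite cover $Y^\sharp\to Y^0$. Let $\tilde Y^0\to Y^0$ be the Galois closure, with group $G$. We obtain a meromorphic map
$$\psi:\tilde Y^0\dashrightarrow S$$
with Zariski dense image. The tautological frame $\iota$ gives a bimeromorphic map over $\tilde Y^0$ from the pull back of $\hat X$ to $\psi^*\mathcal V$. For $\gamma\in G$ we have $\iota\circ\gamma=u_\gamma\,\iota$, where $u_\gamma$ is a meromorphic map to $\PGL$. The pair $(u_\gamma,\psi)$ takes values in
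$$\mathcal I=\{(u,p)\in\PGL\times S\mid up\in S\},$$
which is finite and \'etale over $S$.

\subsection{The moduli are meromorphic}
For $k$ divisible by $m$, consider the line bundle
$$\mathcal L_k=\big(g_*\OO(k(K_{\hat X/Z}+\hat\Delta))\big)^{**}$$
on $Z^1$. The norm $\|\cdot\|$ on the fibers of $g$ is a semipositive singular metric on $\mathcal L_k$ \cite{BP08, PT18}. Its local weights are bounded above. So a section of bounded norm on a dense Zariski open set extends to $Z^1$.

Since $M$ is big, there are sections $x_0,\dots,x_p$ of a multiple of $M$ which vanish on $\bar S\setminus S$ and whose ratios generate $\C(S)$. By (\ref{p-slice}.2) they have bounded norm. Pull them back by $\psi$. The coefficients of the polynomials
$$\prod_{\gamma\in G}\gamma^*\big(\psi^*x_0\cdot T-\psi^*x_i\big)$$
are then bounded sections of one bundle $\mathcal L_k$. We write $x$ for their common leading coefficient, which is nonzero.

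\begin{lemma}\label{l-bounded}
For some multiple $j$ of $k$ there is a nonzero section $s'$ of $\omega_{Z^1/U^1}^{\,j}\otimes\mathcal L_k^{j/k-1}$ with the following property. For every bounded section $c$ of $\mathcal L_k$, the product $s'c$ is a moderate section of $j(K_{X^1/U^1}+\Delta)$.
\end{lemma}
\begin{proof}
By the choice of $Z$, a section of $\omega^{\,j}_{Z^1/U^1}\otimes\mathcal L_k^{j/k}$ over an open subset of $U^1$ gives a holomorphic section of $j(K_{X^1/U^1}+\Delta)$ with the same norm. We apply \eqref{l-exist} in degree $j$ to $\Lambda=(\frac1k-\frac1j)\mathcal L_k$. The bundle $\omega_{Z^1/U^1}^k\otimes\mathcal L_k$ is big on the general fiber. So there are nonzero sections on that fiber for $j\gg0$.

If $s'$ is such a section on $Z_u$, then
$$\|s'\|^{2/j}=\int_{\hat X_u}|s'x|^{2/j}\;g^*\|x\|^{-2/j}.$$
The weights of the metric are bounded above, so locally $\|x\|\ge C^{-1}|x|$, where $x$ is written in a local frame. Hence the integral is finite once $j$ is so large that $(\hat X_u,\hat\Delta_u+\frac1jg^*\operatorname{div}x)$ is klt for general $u$.

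Now \eqref{l-exist} gives a nonzero moderate $s'$. For bounded $c$ we have $\|s'c\|\le C\|s'\|$.
\end{proof}

By \eqref{p-base}, the ratios $c/x=s'c/s'x$ and $s'x/s_0^{j/m}$ lie in $\mathcal M(Y)$. So $\psi^*\C(S)$ is algebraic over $\mathcal M(Y)$. The image of $\tilde Y^0$ in $Y\times\bar S$ therefore lies in an irreducible analytic subset $C$ which is generically finite over $Y$. We enlarge the set $\Sigma$ of \eqref{l-div} so that
\begin{itemize}
\item $Y\setminus\Sigma$ is smooth and lies over $U^1$,
\item over $Y\setminus\Sigma$, the set $C$ is \'etale and maps into $S$, and
\item $s'x/s_0^{j/m}$ is a unit on $Y\setminus\Sigma$.
\end{itemize}
Then $\psi$ is holomorphic over $Y\setminus\Sigma$.

\subsection{The twist is tame}
So far the branch divisors of $\tilde Y^0\to Y^0$ could accumulate over $U\setminus U^0$. The next lemma rules this out.

\begin{lemma}\label{l-etale}
Let $P\subset Y^1$ be a prime divisor not contained in $\Sigma$, and let $E$ be as in \eqref{l-div}. Then $E$ is not a component of $\Delta$, and $\tilde Y^0\to Y^0$ is unramified along $P$. Moreover $\iota$ identifies the pull back of $E$ with the part of $\psi^*\mathcal V$ which lies over $P$.
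\end{lemma}
\begin{proof}
The map $Z\to Y^0$ is an isomorphism over the general point of $P$. The section $s'x$ of $j(K_X+\Delta)$ does not vanish along $E$, because $s_0$ does not. Both factors are holomorphic there, so $x$ does not vanish along $E$ either. As a relative pluricanonical form, it thus has order $-k\delta_E$, where $\delta_E$ is the coefficient of $E$ in $\Delta$. Since $\|x\|$ is bounded, \S\ref{ss-int} gives
$$1\le w_P(x)\le\frac{1-\delta_E}{\ord_E(g^*P)}.$$
Hence $\delta_E=0$ and $\ord_E(g^*P)=1$, and $E$ computes $w_P(x)=1$.

Consider a local branch of $Y^\sharp\to Y^0$ at a general point of $P$. It is a cyclic cover. Let $\gamma$ generate its group, and let $P^\sharp$ be the divisor over $P$. As $C$ is \'etale here, $\psi\circ\gamma=\psi$. So $\iota\circ\gamma=u\,\iota$, where $u$ is a meromorphic section of the pull back of the stabilizer group scheme over $S$. This scheme is closed in $\mathcal I$, so it is finite and unramified over $S$. Therefore $u$ is holomorphic, and it is the identity if it is the identity along $P^\sharp$.

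The map $g$ is smooth at a general point of $E$. So the pull back $E^\sharp$ of $E$ has multiplicity one and is fixed pointwise by $\gamma$. It computes $w_{P^\sharp}(x)$, which equals $1$ by the asymptotics of $\|x\|$. By (\ref{p-slice}.1), the pair $(\psi^*\mathcal V,\ \psi^*\Gamma+\psi^*\mathcal V|_{P^\sharp})$ is plt. Thus $\psi^*\mathcal V|_{P^\sharp}$ is the only divisor computing $w_{P^\sharp}(x)$, and it is the transform of $E^\sharp$. It follows that $\gamma$ acts trivially on it, that is, $u=1$ along $P^\sharp$.

So $u=1$ and $\iota\circ\gamma=\iota$. Distinct points in a general fiber of $Y^\sharp\to Y^0$ are distinct frames, so $\gamma=1$. Hence $Y^\sharp$ is unramified along $P$, and so is its Galois closure.
\end{proof}

\begin{proof}[Proof of \eqref{p-closure}]
By \eqref{l-etale} and purity of the branch locus, $\tilde Y^0$ is \'etale over $Y\setminus\Sigma$. By (E3) it extends to a finite Galois cover $\tilde Y\to Y$. By (E2), $\psi$ is meromorphic on $\tilde Y$. Since $\mathcal I$ is finite over $S$, so are the maps $u_\gamma$.

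The closures of $\psi^*\mathcal V$ and $\psi^*\Gamma$ in $\tilde Y\times\PP^{n'}$ are therefore analytic, and $G$ acts bimeromorphically on the former. The action becomes holomorphic on the closure of its image under
$$(y,v)\mapsto\big(y,(u_\gamma(y)v)_{\gamma\in G}\big)\in\tilde Y\times(\PP^{n'})^G .$$
The quotient $W'$ is projective over $Y$, and over $U^0$ it is bimeromorphic to $X$. Over $Y\setminus\Sigma$ it is a family of pairs $(V,\Gamma)$.

By \eqref{l-etale}, the preimage in $W'$ of a prime divisor $P\not\subset\Sigma$ is the transform of $E$, and the form $s_0\,du^m$ has order zero along it. So over $Y\setminus\Sigma$ the divisor of this form is supported on the image of $\psi^*\Gamma$. Let $W$ be a projective resolution of $W'$. Then (1) holds for $s_0$, and for the other $s_i$ because $s_i/s_0\in\mathcal M(Y)$. Taking $P=Y_Q$ gives (2).
\end{proof}

\section{Proof of the theorems and corollaries}\label{s-proof}

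\begin{proof}[Proof of \eqref{t-main}]
Let $X\to X^0$ be a log resolution as in (a), and let $\Delta_1$ be the positive part of the crepant pull back of $\Delta^0$. Put $\Delta=\Delta_1-\epsilon\lfloor\Delta_1\rfloor$ for a small rational $\epsilon>0$.

Consider a very general fiber. By (b), each component of $\lfloor\Delta_1\rfloor$ either lies in the stable fixed part of $K_X+\Delta_1$ or does not dominate the canonical model. So for small $\epsilon$, the divisor $K_X+\Delta$ is $\Q$-effective on this fiber and has the same Iitaka fibration as $K_X+\Delta_1$. Moreover, for small $\epsilon$, a minimal model of $(X_u,\Delta_u)$ is a weak log canonical model of $(X_u,\Delta_{1,u})$. Indeed, first take a good minimal model for $\Delta_1$, then one for $\Delta$ over the canonical model, and use \cite[2.6]{HX13}. We fix $\epsilon$ which works for a non-meagre set of $u$.

We are now in the setting of \S\ref{ss-setup}. Let $W$ be given by \eqref{p-closure}. Its properties persist when we replace $W$ by a smooth blow up.

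By \eqref{t-gmm}, the pairs $(X,\Delta_1)$ and $(X,\Delta)$ have good minimal models locally over $U^0$. So does $(X^0,\Delta^0)$ if it is klt. Fix one of these pairs, and write $(X^m,\Delta^m)$ for its local models. Neither the set of divisors on $X^m$ nor the numbers $a(E)=a(E;X^m,\Delta^m)$ depend on the local choices. Put
$$\Theta_W=\sum_{E\subset W^0}(1-a(E))\,E,$$
and let $\Theta_W^+$ be its positive part. Since $K_{X^m}+\Delta^m$ is relatively nef, the negativity lemma gives $a(E;W,\Theta_W)\le a(E)$ for every divisor $E$ over $W^0$.

A divisor $X_Q$ over $U^1$ is a full preimage. So it is not contracted on $X^m$, and $a(X_Q)=1$. By (\ref{p-closure}.2), the vertical components of $\Theta_W$ form a tame set, and so do the vertical divisors of $W^0$ which are exceptional over $X^m$.

\medskip\noindent\textbf{Step 1.} \emph{Suppose that $\Theta_W$ is tame.} We identify it with its closure. After blowing up, it is supported on a reduced simple normal crossing divisor $D\subset W$. Consider the divisors $E$ of $X^m$ with $a(E;W,D)=0$. They are toroidal over $(W,D)$. There are finitely many of them, since $D$ has finitely many strata and, locally over $U^0$, only finitely many divisors of $X^m$ are exceptional over $W$. After toroidal blow ups, with $D$ replaced by its reduced preimage, they all lie on $W$.

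Let $\Theta_W^+\le\Delta_W\le D$, with $\Delta_W-\Theta_W$ exceptional over $X^m$. For instance we may take $\Delta_W=\Theta_W^+$. If $E$ is a divisor of $X^m$ which is not on $W$, then $a(E;W,D)$ is a positive integer, and
\begin{equation}\label{eq-chain}
1\le a(E;W,D)\le a(E;W,\Delta_W)\le a(E)\le1.\tag{$**$}
\end{equation}
Thus on a common resolution, the pull back of $K_W+\Delta_W$ exceeds that of $K_{X^m}+\Delta^m$ by an effective divisor which is exceptional over $X^m$. So the two pairs have the same log canonical algebra over $U^0$. By \eqref{t-gmm}, $(W,\Delta_W)$ has a good minimal model $(X',\Delta')$ over $U$. It is crepant to every $(X^m,\Delta^m)$.

\medskip\noindent\textbf{Step 2.} \emph{The klt case.} Suppose that the chosen pair is $(X,\Delta)$, or that it is $(X^0,\Delta^0)$ and is klt. The $s_i$ generate a Veronese subring of the log canonical ring of the very general fiber. So a horizontal divisor $E\subset W^0$ has coefficient $-\frac1m\min_i\ord_E(s_i\,du^m)$ in $\Theta_W$. By (\ref{p-closure}.1), $\Theta_W$ is tame, and Step 1 applies.

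The coefficients of $\Theta_W^+$ are less than one. For $\Delta_W=\Theta_W^+$, equality in \eqref{eq-chain} forces the center of $E$ not to lie in $D$. But then $a(E;W,D)\ge2$. So there is no such $E$, and $W^0\dashrightarrow X^m$ extracts no divisor.

By \eqref{l-rigid}, the sum $R$ of the divisors which it contracts is tame. After further blow ups we may assume that $R\le D$. Take $\Delta_W=\Theta_W^++\epsilon'R$ for a small rational $\epsilon'>0$. Then $(W,\Delta_W)$ is klt, and over $U^0$ the stable fixed part of $K_W+\Delta_W$ has support $R$. So $(X',\Delta')$ is klt, and over $U^0$ it has the same divisors as $X^m$ and is crepant to it. It is therefore a good minimal model of the chosen pair over $U^0$. This proves the theorem for klt pairs.

\medskip\noindent\textbf{Step 3.} \emph{The log canonical case.} Take $W$ and $D$ from Step 2 for the pair $(X,\Delta)$, and now form $\Theta_W$ for $(X,\Delta_1)$. By the choice of $\epsilon$, its horizontal part can be computed by crepant pull back from a minimal model of $(X_u,\Delta_u)$. So each horizontal component is either exceptional over that model or the transform of a component of its boundary. Both kinds lie in $D$. Hence $\Theta_W$ is tame, and Step 1 finishes the proof.
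\end{proof}

\begin{proof}[Proof of \eqref{t-fg}]
We may assume that $U$ is a germ. Replacing $\bar X$ by a log resolution, and $\bar\Delta$ by the positive part of its crepant pull back, does not change the algebra. Since $\bar f$ is proper, (a) holds. We use the notation of the previous proof, with $X=\bar X\times_UU^0$.

Sections of $m(K_{\bar X}+\bar\Delta-\epsilon\lfloor\bar\Delta\rfloor)$ on $\bar X$ have finite volume, so they are moderate. We choose the $s_i$ among them. Then $g:\bar X\dashrightarrow Y$ is meromorphic, and it is the Iitaka fibration of $K_{\bar X}+\bar\Delta$ over $U$. We now follow Fujino and Mori \cite{FM00}, with the moduli part supplied by Section \ref{s-fib}.

By (\ref{p-slice}.3) some multiple of $M$ is free. For its sections $x'$, consider the relative pluricanonical forms $\prod_{\gamma}\gamma^*\psi^*x'$. They span a finite dimensional space $\mathcal Y$ of forms of some degree $k$. The map $\psi$ is meromorphic on all of $\tilde Y$. So by (\ref{p-slice}.2), the norms of these forms have at most logarithmic growth along any prime divisor $P$ on any smooth model of $Y$. For given $P$ and general $x'$, the same holds for the inverse of the norm. By \S\ref{ss-int}, the forms are meromorphic on $\bar X$, and
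$$\min_{y\in\mathcal Y}w_P(y)=1\qquad\text{for all }P.$$

Blow up $Y$ and $\bar X$ so that both are smooth, $g$ is holomorphic, and the following hold.
\begin{itemize}
\item Every divisor whose image in $Y$ has codimension at least two is exceptional over the previous $\bar X$.
\item The moving part of $\mathcal Y$ is free.
\item $(\bar X,\bar\Delta)$ is log smooth over the complement of a simple normal crossing divisor $D_Y$.
\end{itemize}
Replacing $\mathcal Y$ by a power, we may take $k$ sufficiently divisible. Then the $k$-th Veronese subalgebra of our algebra is the section algebra of the line bundle $\mathcal D=(g_*\OO(k(K_{\bar X}+\bar\Delta)))^{**}$.

Let $\xi$ generate $\mathcal D\otimes\omega_Y^{-k}$ at a general point of $P$, and put $B=\sum_P(1-w_P(\xi))P$. We have $w_P(\xi)\ge0$, because $(\bar X,\bar\Delta)$ is log canonical. We have $w_P(\xi)\le1$, because $\xi$ generates $k(K_{\bar X/Y}+\bar\Delta)$ along some divisor dominating $P$. Also $w_P(\xi)=1$ if $P\not\subset D_Y$. Hence $0\le B\le D_Y$.

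By the displayed formula, $\mathcal Y$ is a space of sections of $\mathcal D\otimes\omega_Y^{-k}$ with fixed part $kB$. So $\mathcal D\sim k(K_Y+B+\frac1kH)$, where $H$ is a general member of the moving part. The pair $(Y,B+\frac1kH)$ is log smooth and projective over $U$. By \eqref{t-gmm} the section algebra of $\mathcal D$ is finitely generated, and the theorem follows.
\end{proof}

\begin{proof}[Proof of \eqref{c-alg}]
The fibers have pseudo-effective canonical class \cite{BDPP13}, so (b) holds by \eqref{t-gmm}. Apply \eqref{t-main} with $U$ a normal projective compactification of $U^0$. The space $X'$ is then a projective variety, and $X'\to U$ is algebraic by Chow's theorem.
\end{proof}

\begin{proof}[Proof of \eqref{c-stable}]
Let $(X',\Delta')$ be given by \eqref{t-main}. It is projective over the disc, so we can argue as in \cite[\S6]{HX13}. After a base change it has a semi-stable log resolution $W$. Let $\Delta_W$ be the horizontal part of the positive part of the crepant boundary. After shrinking, $(W,\Delta_W)$ has the given log canonical model over the punctured disc. Its log canonical model over the disc exists by \eqref{t-gmm}. Since $(W,\Delta_W+W_0)$ is log canonical and $W_0\sim0$, this model has the required properties.
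\end{proof}

\section{Remarks on the hypotheses}\label{s-rem}
We give three examples which limit possible extensions of \eqref{t-main} and \eqref{t-fg}.

\begin{ex}[Condition (a) is needed]
Pull back a Lefschetz pencil of quintic surfaces by $\D^*\to\PP^1$, $t\mapsto e^{1/t}$. The total space is smooth and is its own relative canonical model. The general fiber is smooth, and the nodal fibers accumulate at $t=0$. So the family has no proper extension over the disc, and the conclusion of \eqref{t-main} fails.
\end{ex}

\begin{ex}[The minimal model of a log canonical pair need not extend]
Let $E$ be a quotient of $\C$ by a lattice, and let $c_1\ne c_2$ be points of a curve $C$ of genus two. Let $X^0$ be the blow up of $E\times C\times\D^*$ along the sections $(0,c_1,t)$ and $(1/t,c_2,t)$. Let $\Delta^0$ be the strict transform of $E\times\{c_1,c_2\}\times\D^*$. Then $K_{X^0}+\Delta^0$ is the pull back of $K_C+c_1+c_2$, and (a) and (b) hold.

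A minimal model contracts no divisor, so it has the same general fibers as $X^0$. Suppose that it had a projective extension over the disc. The two exceptional curves, and the families of curves $\{e\}\times C$ and $E\times\{c\}$, would be given by components of the relative Chow space. After a finite base change, the difference of the $E$-coordinates of the two centers would then be a meromorphic map from the disc to $E$. But this difference is $1/t$.
\end{ex}

\begin{ex}[A given closure need not have a minimal model]\label{e-hopf}
Let $\bar X$ be the quotient of $(\C^2\setminus0)\times\C$ by $(x,z)\mapsto(2x,z/2)$. The map $\bar X\to U=\C^2$, $(x,z)\mapsto zx$, is proper. Over $U^0=\C^2\setminus0$ it is the trivial family with fiber $\C^*/2^{\mathbb Z}$. Its fiber over the origin is the Hopf surface $H=\{z=0\}$. The invariant form $z\,dx_1\wedge dx_2\wedge dz$ shows that $K_{\bar X}\sim H$.

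A minimal model of $\bar X$ over $U$, even a non-projective one, would have to contract the fixed divisor $H$. But an exceptional divisor over a threefold with compact center is Moishezon, and $H$ is not. So in \eqref{t-main} we cannot ask that $X'$ be bimeromorphic to a given proper closure. Here $X'=(\C^*/2^{\mathbb Z})\times\C^2$.
\end{ex}

We do not know whether the condition on non-klt centers in (b) can be removed from the first assertion of \eqref{t-main}, or from \eqref{t-fg}. Our proofs use it to make the fiber integrals finite and the stabilizers in \eqref{p-slice} finite.

\end{document}
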